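\documentclass[10pt]{amsart}
\usepackage{amsmath,amscd,amsthm,amssymb}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\op}{\operatorname}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oo}{\mathcal O}
\newcommand{\cmod}{\overline{\mathcal M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Higher genus classes as genus zero invariants]{Higher genus Gromov--Witten classes as genus zero invariants of smooth projective varieties}
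\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a smooth projective variety $X$ and a stable pair $(g,n)$, we construct a smooth projective variety $Y$ with the following property. Every genus $g$, $n$-pointed Gromov--Witten class of $X$, paired with any cohomology class of $\cmod_{g,n}\times X^n$, equals a single one-point genus $0$ invariant of $Y$, up to a positive factor exponential in the degree. These classes can therefore be read off linearly from the small quantum product of $Y$. This improves Costello's theorem, which expresses higher genus invariants as sums over trees of descendent invariants of a symmetric product stack.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth complex projective variety $X$. Costello \cite{costello} showed how to compute the descendent invariants of $X$ in genus $g$ from the genus $0$ theory of the stack $S^{g+1}X=[X^{g+1}/S_{g+1}]$. His formula is a sum over trees. Its terms are descendent integrals, with a twisted marked point for each branch point of a cover of $\PP^1$. The genus is thus recorded by the stack structure of the target.

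In this paper we remove the stack structure, and with it the twisted marked points. For $2g-2+n>0$ we construct a smooth projective \emph{variety} $Y$, a linear map $\Phi:H^*(\cmod_{g,n}\times X^n)\to H^*(Y)$, and an injective affine map $\beta\mapsto\hat\beta$ on curve classes, such that
\begin{equation}\label{intro formula}
 \ip{\Phi(\alpha)}^Y_{0,\hat\beta}=C(\beta)\int_{[\cmod_{g,n}(X,\beta)]^{\vir}}\alpha
\end{equation}
for all $\alpha$ and all $\beta$. The factor $C(\beta)$ is the exponential of an affine function of $\beta$, so it amounts to a constant and a rescaling of the Novikov variables. No assumption is made on $X$.

The left side of \eqref{intro formula} is one primary invariant with one marked point. On the right, $\alpha$ may involve $\psi$ classes of $\cmod_{g,n}$, Hodge classes, or classes which are not tautological. It follows that the complete genus $g$, $n$-pointed Gromov--Witten classes of $X$ are contained in the small quantum square of one divisor on $Y$ (Corollary \ref{cor small}). Theorem \ref{main} also allows any number of further marked points, with the same $Y$. As a result all descendent invariants of $X$ in genus $g$ are polynomials in the primary genus $0$ invariants of one smooth projective variety (Corollary \ref{cor descendents}).

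Here is an outline of the construction. We choose a family $\mc P_0\to H$ of twisted genus $0$ curves, carrying \'etale covers of degree $d$ which dominate $\cmod_{g,n}$. The covers define a bundle $\mc X_0\to\mc P_0$ with fibre $X^d$. By Costello's correspondence, sections of $\mc X_0$ over fibres of $\mc P_0\to H$ are maps from genus $g$ curves to $X$. We would like to take for $Y$ a resolution of the coarse space of $\mc X_0$. However, resolving can change the invariants, because of curves in the exceptional locus.

We avoid this by removing the stabilizers one prime $p$ at a time, in two steps. First we replace the target by a complete intersection in a projective bundle over it. The equations are chosen so that the normal bundle of the $\mu_p$-fixed locus becomes self-dual as a representation and has nef determinant, while the virtual class is multiplied by a B\'ezout number. Then we pass to the coarse quotient by $\mu_p$ and resolve it. A dimension count in the degeneration formula shows that this multiplies the invariants by a constant. The count does not depend on the shape of the resolution. It does depend on the target mapping representably to a family of twisted curves, and treating one prime at a time preserves this property.

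\subsection{Relation to previous work}

\subsubsection*{Reduction to genus zero}
The use of covers of genus $0$ curves, and the push-forward formula for virtual classes, come from \cite{costello}. According to \cite{chl}, the idea of using symmetric products is also due to Kontsevich. Herr and Wise \cite{hw} corrected the push-forward formula and its application, and Section \ref{sec curves} adapts their argument. Chou, Herr and Lee \cite{chl} proved a version in quantum $K$-theory. Nesterov \cite{nesterov} related invariants of symmetric products to relative invariants of the product of $X$ with a curve. In these works the symmetric product is treated as a stack. When the quantum cohomology of $X$ is semisimple, its own genus $0$ theory determines all genera, by Givental and Teleman \cite{givental,teleman}.

\subsubsection*{Blow-ups and resolutions}
Genus $0$ invariants are known to be preserved by blow-ups under positivity assumptions. See Gathmann \cite{gathmann}, Hu \cite{hu}, Lai \cite{lai} and Lee--Yun \cite{ly}, and, for weighted blow-ups, He--Hu \cite{hh} and Chen--Du \cite{cd}. Lai gives counterexamples for general centres. Our method in Section \ref{sec graphs}, degeneration followed by a dimension count, is taken from this line of work. Without positivity there are recursive comparisons which involve the invariants of the centre \cite{mp,cdh,cdw}. What we add is a way of creating positivity for any $X$, and a count which applies to resolutions of quotient singularities.

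We also use the device of Kresch and Vistoli \cite{kv} for cutting away a locus in a projective bundle by general hypersurfaces. Counting sections of a Fano complete intersection by B\'ezout's theorem goes back to the proof of Tsen's theorem; compare Lian \cite{lian}.

\subsection{Plan of the paper}
Section \ref{sec moduli} constructs the family of covers and defines the targets we work with. Section \ref{sec virtual} collects facts on virtual classes. Section \ref{sec curves} passes from $X$ to $\mc X_0$. The two steps described above are carried out in Sections \ref{sec degree} and \ref{sec graphs}. The main theorem and its corollaries are proved in Section \ref{sec main}, and Section \ref{sec examples} gives examples.

\subsection{Further questions}
The variety $Y$ depends on choices and has very large dimension. We make no claim that the dimension is optimal. Also, for the cotangent classes of the stack of stable maps, as opposed to those of $\cmod_{g,n}$, our formula is polynomial, as Costello's is. We do not know whether these too can be given by single invariants.

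\subsection{Notation}
We work over $\C$. Cohomology, Chow groups and the space $N_1$ of numerical curve classes have rational coefficients. An \emph{orbifold} is a smooth proper Deligne--Mumford stack with projective coarse space. We identify its cohomology and curve classes with those of the coarse space. An \emph{ample} line bundle on an orbifold is the pull-back of an ample line bundle on the coarse space. A vector bundle is \emph{faithful} if every stabilizer acts faithfully on the fibre. Projective bundles parameterize lines.

Twisted curves and twisted stable maps are as in \cite{agv}. A \emph{sector} is a component of the inertia stack. For a vector bundle $E$ on a twisted curve of genus $0$, Riemann--Roch reads
\[
 \chi(E)=\rk E+\deg E-\sum_x\age_x(E),
\]
where $x$ runs over the marked points.

\section{Moduli stacks}\label{sec moduli}

Fix $g,n$ with $2g-2+n>0$, and put
\[
 d=\max(2g+1,n,3),\qquad b=2g-2+2d,\qquad r=d!\,.
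\]

\subsection{A family of covers}
Let $\mc K$ be the stack of connected \'etale covers $\mc C'\to\mc C$ of degree $d$ of the following kind. The base is a stable twisted curve of genus $0$ with marked points $x_0,\dots,x_b$, and the map $\mc C\to BS_d$ is representable. The monodromy is trivial at $x_0$ and is a transposition at the other marked points. The $d$ points over $x_0$ are ordered. By \cite{acv}, $\mc K$ and its universal curve are orbifolds.

The covers have genus $g$. Marking the first $n$ points over $x_0$ and stabilizing gives a map $\mc K\to\cmod_{g,n}$, which is surjective. Indeed, a line bundle of degree $d$ on a smooth genus $g$ curve is very ample, and a general pencil of its sections is simply branched. So a general effective divisor of degree $d$ is an unramified fibre of a simply branched cover of $\PP^1$.

\begin{lemma}
There is a smooth connected projective variety $H$ with a map to $\mc K$, such that $H\to\cmod_{g,n}$ is surjective and generically finite, and the pull-back $\mc P_0\to H$ of the universal genus $0$ curve has smooth total space. There is a faithful line bundle on $\mc P_0$.
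\end{lemma}

\begin{proof}
An orbifold is a quotient stack \cite{kresch}, so $\mc K$ has a faithful vector bundle $E$. In $\PP(E^{\oplus j}\oplus\Oo^{\oplus j})$ the points with non-trivial stabilizer have codimension at least $j$. Take $j>3g-3+n$, and cut down to dimension $3g-3+n$ by general hyperplane sections of the coarse space. The result has no stabilizers and meets every fibre over $\cmod_{g,n}$. By Bertini's theorem it is smooth, as is the curve over it. Let $H$ be a component which dominates $\cmod_{g,n}$.

For $S\subset\{1,\dots,b\}$, consider the subcurves of fibres which are attached at a single node and carry exactly the marked points in $S$. Let $D_S\subset\mc P_0$ be the reduced divisor they sweep out. Near the attaching node, $\mc P_0$ has a chart with coordinates $u,v,\dots$ in which $D_S$ is $u=0$, and the stabilizer acts faithfully on $u$. Elsewhere $D_S$ is locally pulled back from $H$. Hence the sum of the $D_S$ and the marked gerbes defines a faithful line bundle.
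\end{proof}

Write $P\to H$ for the coarse family, $\sigma_0,\dots,\sigma_b\subset P$ for its marked sections, and $F\in N_1(P)$ for the class of a fibre. The general fibre is smooth.

\begin{lemma}\label{lemma class F}
A map of class $F$ from a connected nodal curve to $P$ has image a fibre $P_h$. Exactly one component maps onto each component of $P_h$, with degree one, and the others are contracted.
\end{lemma}

\begin{proof}
The image lies in a fibre, since its degree over $H$ is zero. For each node of this fibre, the corresponding $D_S$ has opposite non-zero degrees on the two components through the node, and degree zero on the others. As $D_S\cdot F=0$, the map has the same degree over every component. This degree is $\sigma_0\cdot F=1$.
\end{proof}

\subsection{Models}
Let $\mc X$ be a proper Deligne--Mumford stack with projective coarse space and a faithful line bundle $\Lambda$. Then $\mc X=[Q/\Gm]$, where the frame bundle $Q$ of $\Lambda$ is a quasi-projective scheme. For a prime $p$ put
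\[
 \mc X_{(p)}=[(Q/\mu_p)/(\Gm/\mu_p)],
\]
where $Q/\mu_p$ is the quotient scheme. This has the same coarse space as $\mc X$, and each stabilizer $G$ is replaced by $G/(G\cap\mu_p)$. The bundle $\Lambda^p$ descends to a faithful line bundle on $\mc X_{(p)}$.

Write $r=p_1\cdots p_J$ as a product of primes, with $p_1=2$, and define $\mc P_i=(\mc P_{i-1})_{(p_i)}$. Each $\mc P_i\to H$ is a family of twisted curves with coarse space $P$, and carries a faithful line bundle, always denoted $\Lambda$. For $i\ge1$ the marked points are untwisted. The orders of all stabilizers divide $r$, and $\mc P_J=P$.

A \emph{model of level $i$} is a connected orbifold $\mc X$ with a surjective representable map to $\mc P_i$. When $i=0$ we also require that, for $1\le j\le b$, the locus $\mc Z_j$ of points over $\sigma_j$ with non-trivial stabilizer is non-empty and connected. A model of level $J$ is a smooth projective variety.

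Put $b'=b$ if $i=0$, and $b'=0$ otherwise. A \emph{section class} is a class $\beta\in N_1(\mc X)$ with image $F$. Let $M_k(\mc X,\beta)$ be the stack of genus $0$ twisted stable maps of class $\beta$, with $k$ untwisted marked points and $b'$ twisted ones, the $j$th of which maps to the twisted sector $\mc Z_j$. For $\gamma_1,\dots,\gamma_k\in H^*(\mc X)$ write
\[
 \ip{\gamma_1,\dots,\gamma_k}^{\mc X}_\beta=\int_{[M_k(\mc X,\beta)]^{\vir}}\prod_{j=1}^k ev_j^*\gamma_j .
\]

\begin{lemma}\label{lemma vanishing}
Let $E$ be a vector bundle and $A$ an ample line bundle on a model $\mc X$. For all sufficiently large $t$ we have $H^1(\mc C,f^*(E\otimes A^t))=0$ for every $f:\mc C\to\mc X$ in every $M_k(\mc X,\beta)$.
\end{lemma}

\begin{proof}
Choose an ample $A_P$ on $P$ such that $\Lambda^j\otimes A_P$ has no $H^1$ on any fibre of $\mc P_i\to H$, for $0\le j<r$. The $\Lambda^j$ realize every character of every stabilizer. So for large $t$ the bundle $E\otimes A^t$ is a quotient of a sum of bundles $\Lambda^j\otimes A_P$, and it is enough to treat these.

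Let $u$ be the map from $\mc C$ to a fibre of $\mc P_i$. A maximal tree contracted by $u$ maps to some $B\mu_a$. By Lemma \ref{lemma class F}, at most two of its marked points and attaching nodes are twisted, so the associated cyclic cover has genus $0$. Thus, on \'etale charts of the target, $u$ only contracts trees of rational curves, and $R^1u_*\Oo=0$. Since $u$ is an isomorphism outside finitely many points of the target, pull-back by $u$ is surjective on $H^1$ of vector bundles.
\end{proof}

\section{Virtual fundamental classes}\label{sec virtual}

We use Costello's push-forward formula in the form proved by Herr and Wise.

\begin{theorem}[\cite{costello,hw}]\label{theorem hw}
Let $\mf N'\to\mf N$ be a proper morphism of Deligne--Mumford type and of degree $\delta$, between Artin stacks of the same pure dimension. Let $M\to\mf N$ be a map from a Deligne--Mumford stack with a perfect relative obstruction theory. Give $M'=M\times_{\mf N}\mf N'$ the pulled back obstruction theory. Then $[M']^{\vir}$ pushes forward to $\delta[M]^{\vir}$.
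\end{theorem}

Let $q:M'\to M$ be a proper map of Deligne--Mumford stacks with perfect obstruction theories. We call $q$ \emph{virtually smooth} if it has a perfect relative obstruction theory compatible with these. There is then a bivariant class $q^!$ with $q^![M]^{\vir}=[M']^{\vir}$ \cite{manolache1,manolache2}. If the relative virtual dimension is zero, the \emph{virtual degree} of the fibre over $x$ is $\deg q^![x]$. This number is locally constant in any proper family with a perfect relative obstruction theory.

\begin{lemma}\label{lemma virtual}
Let $q$ be virtually smooth.
\begin{enumerate}
\item The class $[M']^{\vir}$ is supported on $q^{-1}(S)$, for a closed substack $S\subset M$ whose dimension is at most the virtual dimension of $M$.
\item If the relative virtual dimension is zero and all fibres have virtual degree $\delta$, then $q_*[M']^{\vir}=\delta[M]^{\vir}$.
\end{enumerate}
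\end{lemma}

\begin{proof}
Write $[M]^{\vir}=\sum a_j[S_j]$ with $S_j$ integral. Then $q^![S_j]$ is a class on $q^{-1}(S_j)$, which gives (1). In (2), $q_*q^![S_j]$ is a multiple of $[S_j]$, and restriction to a general point shows that the multiple is $\delta$.
\end{proof}

\begin{lemma}\label{lemma smooth}
Let $q:\mc U\to\mc X$ be a map of orbifolds. In each of the following cases, the induced map of stacks of genus $0$ twisted stable maps is virtually smooth whenever it is defined.
\begin{enumerate}
\item $\mc U$ is a complete intersection of ample divisors in a projective bundle $\mc W\to\mc X$.
\item $q$ is smooth, and maps to $\mc U$ are taken relative to a divisor $\mc E$ which is smooth over $\mc X$, in the sense of \cite{af}.
\end{enumerate}
\end{lemma}

\begin{proof}
Factor the map through the Artin stack $\mf M(\mc X)$ of all maps from twisted prestable curves, not necessarily stable or representable. Stabilization is locally pulled back from a flat map between smooth stacks of twisted curves, and it does not change $R\Gamma(f^*T_{\mc X})$. So it is flat and a local complete intersection, and it respects the obstruction theories, as in \cite{behrend}.

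The transitivity triangle of cotangent complexes gives a compatible obstruction theory relative to $\mf M(\mc X)$. We must check that its dual has no cohomology in degree $2$. In case (1) the dual is $R\Gamma f^*[T_{\mc W/\mc X}\to N_{\mc U/\mc W}]$, and $H^1(f^*N_{\mc U/\mc W})=0$ in genus $0$.

In case (2) we work relative to the product of $\mf M(\mc X)$ with the smooth stack of twisted expansions. The dual is $R\op{Hom}(f^*\Omega,\Oo)$. Here $\Omega$ is the sheaf of differentials of the expanded target over $\mc X$, with logarithmic poles along its boundary divisor. The expanded target has nodal singularities over $\mc X$, and $f$ is transversal to them. So $f^*\Omega$ has projective dimension at most one and is locally free outside a finite set. Hence $\op{Ext}^2(f^*\Omega,\Oo)=0$.
\end{proof}

\section{Stable curves in $X$}\label{sec curves}

Put $\mc X_0=\mc P_0\times_{BS_d}S^dX$. This is a bundle over $\mc P_0$ with fibre $X^d$. It is a model of level $0$, because $\mc Z_j$ is a bundle with fibre $X^{d-1}$ over the $j$th marked gerbe.

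Let $\mc C_H\to\mc P_0$ be the universal cover of degree $d$. Its base change $\tau:\mc X_0^+\to\mc X_0$ has a natural map to $\mc C_H\times X$, and so to $\cmod_{g,n+1}\times X$. The preimage of $\sigma_0$ is a divisor $\iota:H\times X^d\to\mc X_0$, which maps to $\cmod_{g,n}\times X^n$. Pulling back and applying $\iota_*$ and $\tau_*$ defines
\[
 \Phi_0:H^*(\cmod_{g,n}\times X^n)\to H^*(\mc X_0),\qquad
 \Psi_0:H^*(\cmod_{g,n+1}\times X)\to H^*(\mc X_0).
\]
Stabilization and evaluation give maps
\begin{align*}
 \epsilon_0&:\cmod_{g,n+k}(X,\beta)\to\cmod_{g,n}\times X^n,\\
 \epsilon_j&:\cmod_{g,n+k}(X,\beta)\to\cmod_{g,n+1}\times X\qquad(1\le j\le k).
\end{align*}
The map $\epsilon_0$ uses the first $n$ points. The map $\epsilon_j$ keeps these and the $(n+j)$th point, and evaluates at the latter.

A map $\mc C\to\mc X_0$ consists of a map $\mc C\to\mc P_0$ and a map to $X$ from the induced cover $\mc C'=\mc C\times_{\mc P_0}\mc C_H$. The class of $\mc C'\to X$ is the image of the class of $\mc C$ under the map $N_1(\mc X_0)\to N_1(X)$ dual to $\tau_*$.

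\begin{lemma}
There is an affine map $\beta\mapsto\beta_0$, lifting $N_1(X)$ to section classes of $\mc X_0$, such that every genus $0$ map in a section class over $\beta$ has class $\beta_0$.
\end{lemma}

\begin{proof}
Apply the K\"unneth formula to the $S_d$-cover of $\mc X_0$. It shows that $H^2(\mc X_0)$ is spanned by $H^2(P)$ and the classes
\[
 \tau_*y,\qquad \tau_*x\cdot\tau_*x',\qquad \tau_*(a\cdot x),
\]
with $y\in H^2(X)$, $x,x'\in H^1(X)$ and $a\in H^1(\mc C_H)$. Classes of the second kind vanish on genus $0$ curves. Since $H$ dominates $\cmod_{g,n}$, the Jacobians of $\mc C_H\to H$ have no constant factor. The Albanese map of $\mc C_H$ therefore contracts the general fibre, and hence every fibre. So classes of the third kind also vanish on our curves.

Thus the affine span of the section classes represented in genus $0$ injects into $N_1(X)$. The space of all section classes surjects onto $N_1(X)$, as one sees by adding curves in a fibre $X^d$. Extend the inverse of the injection to an affine lifting.
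\end{proof}

\begin{proposition}\label{prop A}
Let $\delta$ be the degree of $H\to\cmod_{g,n}$. Then
\[
 \ip{\Phi_0\alpha,\Psi_0\gamma_1,\dots,\Psi_0\gamma_k}^{\mc X_0}_{\beta_0}
 =\delta\int_{[\cmod_{g,n+k}(X,\beta)]^{\vir}}\epsilon_0^*\alpha\prod_{j=1}^k\epsilon_j^*\gamma_j .
\]
\end{proposition}

\begin{proof}
Let $M^+$ be the base change of $M_{1+k}(\mc X_0,\beta_0)$ by $\iota$ at the first untwisted point and by $\tau$ at the others, with the pulled back virtual class. By the projection formula, the left side is the integral of $\alpha\prod\gamma_j$ over $M^+$.

Let $\mf N$ be the stack of representable maps $\mc C\to\mc P_0$ of class $F$ from twisted prestable curves of genus $0$, marked as follows. There are twisted points over $\sigma_1,\dots,\sigma_b$, a point over $\sigma_0$, and $k$ further untwisted points, each with a lift to $\mc C_H$. As $c_1(\mc P_0)\cdot F=2-b/2$, the expected dimension of $\mf N$ is
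\[
 (\dim H+1)-3+(2-b/2)+b/2+k=\dim H+k .
\]
The locus where $\mc C$ is smooth is open in the $k$th fibre power of $\mc C_H$ over $H$, so it is smooth of this dimension. In general, Lemma \ref{lemma class F} identifies a fibre $P_h$ with the stabilization of the $(b+1)$-pointed coarse curve. For fixed $h$, the curves with $j$ more nodes than $P_h$ form a stack of dimension $k-j$, the twisted structure being a finite amount of data. So the locus of singular curves has smaller dimension. Hence $\mf N$ is a local complete intersection of the expected dimension, and its virtual class is its fundamental class. Consequently $[M^+]^{\vir}$ is defined by the obstruction theory $R\Gamma(\mc C',T_X)^\vee$ relative to $\mf N$.

The coarse curve $C'$ of $\mc C'$ is a fibre of the coarse family of $\mc C_H$ with trees of rational curves inserted. It has $n+k$ marked points. Let $\mf M_{g,n+k}$ be the stack of prestable curves. Following \cite[Section 3.1]{hw}, let $\mf N'$ parameterize objects of $\mf N$ together with a contraction $C'\to C''$ of rational trees onto a curve in $\mf M_{g,n+k}$, such that
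\[
 \mc C\to\mc P_0\times_{BS_d}S^dC''
\]
is stable. A contraction deforms uniquely with its source, so $\mf N'\to\mf N$ is \'etale. The stack $\mf N'$ is closed in a finite cover of a stack of twisted stable maps to the displayed target, so it is proper over $\mf M_{g,n+k}$. Stabilizing $C'\to X$ gives a square
\[
\begin{CD}
 M^+ @>>> \cmod_{g,n+k}(X,\beta)\\
 @VVV @VVV\\
 \mf N' @>>> \mf M_{g,n+k}.
\end{CD}
\]
It is Cartesian. To see this, suppose that $C''\to X$ is stable. A component of $\mc C$ which is unstable for the map to $\mc X_0$ is covered by rational curves with at most two special points and constant image in $X$. These are contracted in $C''$, so the two stability conditions agree.

Passing from $\mc C'$ to $C''$ does not change the cohomology of $T_X$, so the obstruction theories agree. The lower map has degree $\delta$, as one sees on smooth curves. The classes $\alpha,\gamma_j$ on $M^+$ are the pull-backs of $\epsilon_0^*\alpha,\epsilon_j^*\gamma_j$, and the result follows from Theorem \ref{theorem hw}.
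\end{proof}

\section{Finite degree theorem}\label{sec degree}

Let $p$ be a prime dividing $r$. In a model $\mc X=[Q/\Gm]$, the points whose stabilizer contains $\mu_p$ form the smooth closed substack $\mc Z=[Q^{\mu_p}/\Gm]$. Let $N$ be its normal bundle. We call the model \emph{$p$-regular} if
\begin{itemize}
\item $N$ has the same rank $c\ge3$ on all components of $\mc Z$;
\item each fibre of $N$ is a self-dual representation of the stabilizer;
\item $\det N$ is nef.
\end{itemize}

\begin{theorem}\label{theorem B}
For any model $\mc X$ there are a $p$-regular model $\mc U$ of the same level, a map $q:\mc U\to\mc X$ over $\mc P_i$, an affine lifting $\beta\mapsto\tilde\beta$ of section classes, and an affine function $\nu$, such that for all $k$ and $\beta$
\[
 q_*[M_k(\mc U,\tilde\beta)]^{\vir}=r^{\nu(\beta)}[M_k(\mc X,\beta)]^{\vir}.
\]
\end{theorem}

\subsection{Construction}
Fix an ample $A$ on $\mc X$. For a large integer $t$ put
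\[
 V=T_{\mc X}\otimes(\Lambda\oplus\dots\oplus\Lambda^{r-1})\otimes A^t,\qquad
 s=\dim\mc X+\rk V,\qquad m=2rs-\rk V .
\]
For $f\in M_k(\mc X,\beta)$, Riemann--Roch gives
\[
 y:=\chi(f^*V)+m=c_1(V)\cdot\beta+y_0 .
\]
The constant $y_0\in\frac12\Z$ is independent of $f$, $k$ and $\beta$, because the $\mc Z_j$ are connected. For $t'$ large compared with $t$, put
\[
 L=(\det V)^{-r}\otimes\Oo\bigl(-(1+ry_0)\sigma_0\bigr)\otimes A^{(rs+1)t'} .
\]
This line bundle comes from the coarse space. Define the affine functions
\[
 \ell=L\cdot\beta,\qquad e=st'A\cdot\beta-y,\qquad \nu=s(\ell+re+1).
\]
Since $\ell+1=(rs+1)t'A\cdot\beta-ry$, we have
\begin{equation}\label{eq numerical}
 (rs+1)e=s(\ell+1)-y .
\end{equation}

Let $\mc W=\PP(V\oplus\Oo^{m+1})$, with fibre coordinates $(v,z)$. We take $t$, and then $t'$, large enough for the following to hold.
\begin{enumerate}
\item[(a)] $L$ is globally generated, and $\Oo(r)\otimes L$ is ample on $\mc W$.
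\item[(b)] $V$ and $\Sym^rV^\vee\otimes L$ have no $H^1$ on any curve in any $M_k(\mc X,\beta)$.
\item[(c)] Whenever $M_k(\mc X,\beta)$ is non-empty, $e$ is an integer with $0\le e\le\ell$.
\item[(d)] There are $\phi_1,\dots,\phi_s\in H^0(\Sym^rV^\vee\otimes L)$ with no common zero on $\PP(V)$.
\end{enumerate}
Condition (b) follows from Lemma \ref{lemma vanishing}. In (c), $e\ge0$ because $y$ is bounded by a multiple of $A\cdot\beta$ on effective section classes, and $e\le\ell$ follows from \eqref{eq numerical} and $y\ge0$. For (d), embed $V$ as a subbundle of a sum of line bundles $\Lambda^j\otimes A^a$. The $r$th powers of these come from the coarse space. So for large $t'$, multiples of the $r$th powers of the coordinates generate $\Oo(r)\otimes L$ on $\PP(V)$. As $\dim\PP(V)=s-1$, any $s$ general sections have no common zero.

Choose general forms $G_1,\dots,G_s$ of degree $r$ in $z$, with coefficients in $H^0(L)$. Let $\mc U\subset\mc W$ be given by
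\begin{equation}\label{eq U}
 \phi_j(v)=G_j(z),\qquad 1\le j\le s .
\end{equation}
By (d) we have $z\neq0$ on $\mc U$, so there is a finite map $\mc U\to\mc X\times\PP^m$. By Bertini's theorem $\mc U$ is smooth of dimension $m$. The Lefschetz theorem, which holds rationally for orbifolds, shows that $\mc U$ is connected and that $N_1(\mc U)=N_1(\mc X)\oplus\Q$. The second coordinate is the degree of $\Oo(1)$. We set $\tilde\beta=(\beta,e)$.

At level $0$, the locus $\mc Z_j$ of $\mc U$ is cut out by $s$ ample divisors in the bundle $\PP(V^{\mu_2}\oplus\Oo^{m+1})$ over the locus $\mc Z_j$ of $\mc X$. It is non-empty and connected, since $m>s$. Hence $\mc U$ is a model.

At a point of $\mc U$, the stabilizer acts trivially on $A$, $L$ and $\Oo(1)$. Up to trivial summands, the tangent representation is therefore
\[
 T_{\mc X}\otimes(\Oo\oplus\Lambda\oplus\dots\oplus\Lambda^{r-1}),
\]
which is a multiple of the regular representation. So $N$ is self-dual, of rank $c=r(1-1/p)\dim\mc X\ge3\dim\mc X$. Moreover $N$ has the class of the $\mu_p$-moving part of $T_{\mc X}\oplus V(1)$. Its determinant is thus a positive power of $A^t(1)$, tensored with a line bundle which comes from the $\mu_p$-fixed locus of $\mc X$ and does not depend on $t$. Since $\Oo(1)$ is nef on $\mc U$, the model $\mc U$ is $p$-regular for large $t$.

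\subsection{The degree}
\begin{proof}[Proof of Theorem \ref{theorem B}]
By Lemma \ref{lemma smooth}, the map from $M_k(\mc U,(\beta,e'))$ to $M_k(\mc X,\beta)$ is virtually smooth. By \eqref{eq numerical}, its relative virtual dimension is
\begin{equation}\label{eq rho}
 \chi(f^*V)+e'\rk V+(m+1)(e'+1)-1-s(\ell+re'+1)=(rs+1)(e'-e).
\end{equation}
By Lemma \ref{lemma virtual}, it is enough to show that for $e'=e$ every fibre has virtual degree $r^\nu$.

The fibre over $f:\mc C\to\mc X$, with its obstruction theory, depends only on the marked curve $\mc C$ and the pull-backs of $V,L,\phi_j,G_j$. It parameterizes contractions $\tilde{\mc C}\to\mc C$ with a stable lift of degree $e$ to the locus \eqref{eq U} over $\mc C$. This description gives a proper family with a perfect relative obstruction theory over any family of such data in which $L$ is nef and the $\phi_j$ have no common zero on $\PP(V)$. Twisted curves and vector bundles on them are unobstructed, and the sections $\phi_j,G_j$ extend by (a) and (b). So we may deform the data, and assume that $\mc C$ is smooth, that $H^1(\mc C,V)=0$, and that the $G_j$ are general forms with coefficients in $H^0(\mc C,L)$.

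Write $\Oo(1)$ also for the degree one bundle on the coarse curve $\PP^1$. A section of degree $e'$ is a solution of \eqref{eq U} in
\[
 \PP_{e'}=\PP\bigl(H^0(V(e'))\oplus H^0(\Oo(e'))^{m+1}\bigr)
\]
for which $z$ has no base points. Each of the $s$ equations takes values in $H^0(\Oo(\ell+re'))$.

Suppose that $0\le e'\le e$ and that $z$ has no base points. Two general combinations of its coordinates have no common zero. Their Koszul complex shows that multiplication by them maps $H^0(\Oo(a))^2$ onto $H^0(\Oo(a+e'))$ whenever $a\ge e'-1$. As $\ell\ge e$, it follows that $G_j\mapsto G_j(z)$ maps onto $H^0(\Oo(\ell+re'))$. The incidence variety of pairs of forms and sections is therefore smooth of the expected dimension. So for general $G_j$, the scheme of sections of degree $e'$ is smooth of dimension \eqref{eq rho}. It is empty for $e'<e$, and finite and reduced for $e'=e$.

A tree of $\tilde{\mc C}$ contracted to a point of $\mc C$ carries at most one marked point. By stability it has positive degree, and the main component would then be a section of degree less than $e$. So there are no such trees, and our fibre is the scheme of sections of degree $e$.

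Finally, every solution of \eqref{eq U} in $\PP_e$ is a section. If $z=0$ then $v=0$ by (d). Otherwise write $z=wz'$, where $z'$ has no base points. Then $\phi_j(v/w)=G_j(z')$ is regular for all $j$, so $v/w$ is regular, again by (d). Thus $(v/w,z')$ is a section of degree $e-\deg w$, and $w$ must be constant.

The space $\PP_e$ has dimension $\nu$, and \eqref{eq U} consists of $\nu$ scalar equations of degree $r$. By B\'ezout's theorem there are $r^\nu$ solutions.
\end{proof}

\section{Graphs}\label{sec graphs}

In this section $\mc X=[Q/\Gm]$ is a $p$-regular model of level $i<J$, where $p=p_{i+1}$. We keep the notation $\mc Z,N,c$. Put $Z=[Q^{\mu_p}/(\Gm/\mu_p)]$, so that $\mc Z\to Z$ is a $\mu_p$-gerbe.

Define a resolution $Q'\to Q/\mu_p$ as follows. If $p=2$, blow up $Q^{\mu_2}$ and divide by $\mu_2$. If $p$ is odd, use functorial resolution \cite[Theorem 3.36]{kollar}. This is a sequence of blow-ups which is an isomorphism over the smooth locus and commutes with smooth pull-back. In particular it is equivariant. Then
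\[
 \mc X'=[Q'/(\Gm/\mu_p)]
\]
is a model of level $i+1$. Let $\pi$ be the birational map from its coarse space to that of $\mc X$. For $j\le b'$ let $E_j$ be the exceptional divisor over $\mc Z_j$. The coarse spaces are $\Q$-factorial. So a section class $\beta$ has a unique lift $\beta'$ with degree $1$ on $E_1,\dots,E_{b'}$ and degree $0$ on all other exceptional divisors. This lift is affine in $\beta$.

\begin{theorem}\label{theorem C}
There is a constant $C'\in\Q_{>0}$ such that, for all $k$, $\beta$ and $\gamma_j$,
\[
 \ip{\pi^*\gamma_1,\dots,\pi^*\gamma_k}^{\mc X'}_{\beta'}=C'\ip{\gamma_1,\dots,\gamma_k}^{\mc X}_\beta .
\]
\end{theorem}

The sector $\mc Z_j$ has age $c/2$, and $E_j$ has discrepancy $c/2-1$. So both stacks of stable maps have virtual dimension
\[
 \Delta=\dim\mc X-3+c_1(\mc X)\cdot\beta+k+b'(1-c/2).
\]
We may assume that the $\gamma_j$ are homogeneous, of total degree $2\Delta$.

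\subsection{Two degenerations}
Let $\mc M$ be the blow-up of $\mc X\times\A^1$ along $\mc Z\times0$. Its special fibre is $\tilde{\mc X}\cup_{\mc E}\mc R$. Here $\tilde{\mc X}$ is the blow-up of $\mc X$ along $\mc Z$, $\mc E=\PP(N)$, and $\mc R=\PP(N\oplus\Oo)$.

In $\mc M\setminus\tilde{\mc X}$ the $\mu_p$-fixed locus is $\mc Z\times\A^1$, which is closed in $\mc M$. Apply the above quotient and resolution to $\mc M\setminus\tilde{\mc X}$, and glue the result to $\mc M\setminus(\mc Z\times\A^1)$. Call the resulting family $\mc M'$. The singularities being resolved are \'etale locally $(\A^c/\mu_p)\times Q^{\mu_p}\times\A^1$, and the resolution comes from the first factor. Hence $\mc M'$ is smooth, its general fibre is $\mc X'$, and its special fibre is $\tilde{\mc X}\cup_{\mc E}\mc R'$, with $\mc R'$ smooth over $Z$. The pair $(\tilde{\mc X},\mc E)$ is the same in both families, and it maps representably to $\mc P_i$.

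We apply the degeneration formula \cite[Theorem 0.4.1]{af} to $\mc M$ and to $\mc M'$. In genus $0$ it writes each side of Theorem \ref{theorem C} as a sum over bipartite trees $\Gamma$, of the following form.
\begin{itemize}
\item An \emph{outer} vertex $v$ labels a stack $M_v$ of relative stable maps to $(\tilde{\mc X},\mc E)$.
\item An \emph{inner} vertex $w$ labels a stack $M_w$ of relative stable maps to $(\mc R,\mc E)$ or $(\mc R',\mc E)$.
\item An edge $e$ carries a contact order $o_e\in\Q_{>0}$ and a sector $\mc E_e$ of $\mc E$. The monodromies at its two ends are inverse to each other.
\item The marked points and the curve class are distributed over the vertices.
\end{itemize}
The contribution of $\Gamma$ is an integral over the product of the virtual classes, with a positive coefficient depending only on the edges and the automorphisms of $\Gamma$. The integrand is the product of the $ev_j^*\gamma_j$ and the diagonal classes of the $\mc E_e$.

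In $\mc M$ the twisted marked points map to $\mc Z_j\times\A^1$, so they lie on inner vertices. In $\mc M'$ there are none. For a vertex $u$, let $a_u$ be its valence, $b_u$ its number of twisted marked points, and $m_u$ its total number of edges and marked points. Let $\beta_u$ be the image of its class in $N_1(\mc X)$, or in $N_1(Z)$ if $u$ is inner. Let $Z_e$ be the sector of $Z$ under $\mc E_e$.

\subsection{The dimension of a graph}
The logarithmic tangent bundle of $(\tilde{\mc X},\mc E)$ has first Chern class $c_1(\mc X)-c\,\mc E$. Its restriction to $\mc E$ is an extension of $T_Z$ by $N(-\mc E)$. So the virtual dimension of an outer vertex is
\[
 \Delta_v=\dim Z+c-3+c_1(\mc X)\cdot\beta_v+m_v-\sum_{e\ni v}\bigl(\age_{e,v}(T_Z)+\kappa_e\bigr),
\]
where $\kappa_e=c\,o_e+\age_{e,v}(N(-\mc E))$.

\begin{lemma}\label{lemma kappa}
We have $\kappa_e\ge c/2$. If the monodromy at $e$ is trivial then $\kappa_e\ge c$.
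\end{lemma}

\begin{proof}
Let $x_1,\dots,x_c\in[0,1)$ be the ages of the eigenlines of $N$. The age of $\Oo(\mc E)$ is the fractional part $\{o_e\}$, so
\[
 \kappa_e=\sum_{j=1}^c\bigl(o_e+\{x_j-o_e\}\bigr).
\]
The $j$th term is positive and congruent to $x_j$ modulo $\Z$. It is therefore at least $x_j$, and at least $1$ if $x_j=0$. By self-duality the non-zero $x_j$ are symmetric about $1/2$.
\end{proof}

To an inner vertex we assign the dimension of its image among maps to $Z$:
\[
 \Delta_w=\dim Z-3+c_1(Z)\cdot\beta_w+m_w-\sum_{e\ni w}\age_{e,w}(T_Z)+\varepsilon_w .
\]
Here $\varepsilon_w=3-m_w$ if $\beta_w=0$ and $m_w\le2$, and $\varepsilon_w=0$ otherwise. Twisted marked points contribute no age, since their monodromy becomes trivial in $Z$. If $\varepsilon_w=0$, then $\Delta_w$ is the virtual dimension of the corresponding stack $B_w$ of stable maps to $Z$. If $\varepsilon_w>0$, it is the dimension of a sector of $Z$ through which all the evaluation maps factor, and we let $B_w$ be the coarse space of this sector. Put
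\[
 \Delta_\Gamma=\sum_v\Delta_v+\sum_w\Delta_w-\sum_e\dim Z_e .
\]

\begin{lemma}\label{lemma dimension}
If $\Delta_\Gamma<\Delta$, the contribution of $\Gamma$ is zero.
\end{lemma}

\begin{proof}
The sector $\mc E_e$ is a projective bundle over a gerbe over $Z_e$. So its diagonal class is a multiple, in the cohomology ring, of the pull-back of the diagonal class of $Z_e$. The integrand is therefore divisible by a class of degree $2(\Delta+\sum_e\dim Z_e)$ pulled back from $\prod_vM_v\times\prod_wB_w$.

On the other hand, the product of the virtual classes is supported over a closed substack of this product of dimension at most $\sum_v\Delta_v+\sum_w\Delta_w$. For inner vertices with $\varepsilon_w=0$ this follows from Lemmas \ref{lemma smooth}(2) and \ref{lemma virtual}(1), and for the other vertices it is clear. The class in question vanishes on that substack for degree reasons.
\end{proof}

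Let $O$ be the set of outer vertices. We have $\age_{e,v}(T_Z)+\age_{e,w}(T_Z)=\dim Z-\dim Z_e$, and $\Gamma$ has one more vertex than it has edges. Adding up gives
\begin{equation}\label{eq difference}
 \Delta_\Gamma-\Delta=I_1+I_2-\sum_wc_1(N)\cdot\beta_w\le I_1+I_2,
\end{equation}
where
\[
 I_1=c(|O|-1)-\sum_e\kappa_e+\frac{b'c}2,\qquad
 I_2=\sum_w(\varepsilon_w+b_w-a_w)-b' .
\]

\subsection{The graphs which contribute}

\begin{proposition}\label{prop star}
Suppose that the contribution of $\Gamma$ is non-zero. Then $\Gamma$ has one outer vertex, which carries all the untwisted marked points, and $b'$ inner vertices, one over each of $\sigma_1,\dots,\sigma_{b'}$. Every inner vertex has $\beta_w=0$, and every edge has $o_e=1/2$.
\end{proposition}

\begin{proof}
Since the pull-back of the diagonal is non-zero, there are maps in the $M_u$ which glue. They give a map of class $F$ from a genus $0$ curve onto a fibre $P_h$. The inner vertices are contracted in $P_h$, because $\mc Z$ lies over the twisted points of $\mc P_i$. In particular $b_w\le1$.

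Call an outer vertex \emph{main} if its curve is not contracted in $P_h$, and \emph{minor} otherwise. Let $n_0\ge1$ be the number of main vertices. Call a connected component of the complement of the main vertices a \emph{cluster}. Each cluster lies over one point of $P_h$. We make three observations.

First, a cluster is joined to the rest of $\Gamma$ by one or two edges, and by only one if it lies over a smooth point of $P_h$. This follows from Lemma \ref{lemma class F}, since each such edge leads to a different non-contracted branch through that point. Let $n_1$ be the number of clusters joined by one edge.

Second, there is a cluster over $\sigma_j$ for each $1\le j\le b'$, so that $n_1\ge b'$. If there were none, the part of the curve near $\sigma_j$ would belong to one outer vertex and would map to $\mc P_0$. The non-contracted component has non-trivial monodromy over $\sigma_j$. As there is no twisted marked point or edge there, this point would be a node joining it to a contracted tree. That tree would map to $B\mu_2$ with non-trivial monodromy at just one of its marked or attaching points. This is impossible, because the product of these monodromies is trivial.

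Third, a minor vertex maps to some $B\mu_a\subset\mc P_i$. If it has valence one, the monodromy at its edge is trivial in $\mc P_i$, for the same reason. By representability it is trivial in $\mc E$. So this edge has $\kappa_e\ge c$.

Let $\lambda$ be the number of minor vertices of valence one, and put
\[
 \theta=\sum_{v\text{ minor}}\max(a_v-2,0).
\]
The sum of $a_u-2$ over a cluster is $-1$ if the cluster is joined by one edge, and $0$ if it is joined by two. Hence
\[
 \sum_w(a_w-2)+\theta-\lambda=-n_1 .
\]
The number of edges is $\sum_wa_w$, so $|O|-1=\sum_w(a_w-1)$. Lemma \ref{lemma kappa} and the third observation now give
\begin{equation}\label{eq I1}
 I_1\le\frac c2\Bigl(\sum_w(a_w-2)-\lambda+b'\Bigr)=-\frac c2(n_1-b'+\theta).
\end{equation}

We turn to $I_2$. If $a_w\ge2$ then $\varepsilon_w+b_w\le1$. If $a_w=1$ then $\varepsilon_w+b_w\le2$, with equality only if $\beta_w=0$ and $w$ has no untwisted marked point. Let $n_2\le n_1$ be the number of inner leaves adjacent to main vertices. A minor vertex is adjacent to at most $a_v-1$ inner leaves, since one of its edges leads towards a main vertex. So the number of inner leaves is at most $n_2+(|O|-n_0)+\theta$. Therefore
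\begin{equation}\label{eq I2}
\begin{split}
 I_2&\le n_2+(|O|-n_0)+\theta-(|O|-1)-b'\\
 &=n_2-b'+\theta-(n_0-1).
\end{split}
\end{equation}
Combining \eqref{eq difference}, \eqref{eq I1} and \eqref{eq I2}, we find
\[
 \Delta_\Gamma-\Delta\le-\Bigl(\frac c2-1\Bigr)(n_1-b'+\theta)-(n_1-n_2)-(n_0-1)\le0 .
\]
By Lemma \ref{lemma dimension}, equality holds throughout. As $c\ge3$, we get $n_0=1$ and $n_2=n_1=b'$. With one main vertex, every cluster is joined by one edge. So the clusters are $b'$ inner leaves, one over each $\sigma_j$. Equality in \eqref{eq I2} shows that they have $\beta_w=0$ and no untwisted marked points. Equality in \eqref{eq I1} gives $\kappa_e=c/2$. Since $\kappa_e\ge c\,o_e$ and $o_e\in\frac12\Z_{>0}$ over $\sigma_j$, we have $o_e=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem C}]
The outer vertex in Proposition \ref{prop star} is the same for both degenerations, because its class is determined by $\beta$ and the contact orders. If $b'=0$ this proves the theorem, with $C'=1$.

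Suppose that $b'=b$, so that $p=2$. Consider the inner vertex over $\sigma_j$, whose curves lie in fibres over $Z$. For $\mc R$ the fibre is $[\PP^c/\mu_2]$. The curves have degree $1/2$ and pass through the origin, so they are the quotients of the lines through the origin.

For $\mc R'$ the fibre is $\PP(\Oo(-2)\oplus\Oo)\to\PP^{c-1}$, with a square root taken along the section at infinity. The zero section is the limit of $E_j$. A curve with contact order $1/2$ and degree $a\ge0$ over $\PP^{c-1}$ has degree $1-2a$ on the zero section. Since $E_j\cdot\beta'=1$, we have $a=0$. The curves are therefore the fibres of the ruling.

In both cases $M_w$ maps bijectively on points to the twisted sector $\PP(N)|_{\mc Z_j}$, and has the expected dimension $\dim\mc X-1$. Its virtual class pushes forward to a positive multiple of the fundamental class. So each side of the theorem is a positive multiple of the same relative invariant of $(\tilde{\mc X},\mc E)$, in which the unit class of this sector is inserted at each edge. The multiples do not depend on $k$, $\beta$ or the $\gamma_j$.
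\end{proof}

\section{From genus $g$ classes of $X$ to genus $0$ invariants of $Y$}\label{sec main}

\begin{theorem}[Main theorem]\label{main}
Let $X$ be a smooth complex projective variety, and let $2g-2+n>0$. There are a smooth projective variety $Y$, linear maps
\[
 \Phi:H^*(\cmod_{g,n}\times X^n)\to H^*(Y),\qquad
 \Psi:H^*(\cmod_{g,n+1}\times X)\to H^*(Y),
\]
an injective affine map $N_1(X)\to N_1(Y)$, $\beta\mapsto\hat\beta$, a constant $C_0\in\Q_{>0}$ and an affine function $\nu$ on $N_1(X)$, such that
\[
 \ip{\Phi\alpha,\Psi\gamma_1,\dots,\Psi\gamma_k}^Y_{0,\hat\beta}
 =C_0\,r^{\nu(\beta)}\int_{[\cmod_{g,n+k}(X,\beta)]^{\vir}}\epsilon_0^*\alpha\prod_{j=1}^k\epsilon_j^*\gamma_j
\]
for all $\beta$, all $k\ge0$, and all $\alpha,\gamma_1,\dots,\gamma_k$.
\end{theorem}

\begin{proof}
Start with the model $\mc X_0$ and Proposition \ref{prop A}. Given a model $\mc X_i$ of level $i<J$, Theorem \ref{theorem B} gives a $p_{i+1}$-regular model over it. Applying Theorem \ref{theorem C} to that model gives a model $\mc X_{i+1}$ of level $i+1$. At each stage the insertions are pulled back, section classes are lifted by an affine map, and the invariants are multiplied by a positive constant and by $r$ to an affine power.

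The model $Y=\mc X_J$ is a smooth projective variety. Let $\Phi$ and $\Psi$ be the pull-backs of $\Phi_0$ and $\Psi_0$, and let $\hat\beta$ be the iterated lift of $\beta_0$. Since $\hat\beta$ maps to $\beta$, the map $\beta\mapsto\hat\beta$ is injective.
\end{proof}

Write $C(\beta)=C_0r^{\nu(\beta)}$. Let $D\in H^2(Y)$ be the pull-back of $\sigma_0$. Then $D=\Phi(1)$ and $D\cdot\hat\beta=1$.

\begin{corollary}\label{cor small}
Let $(D\star D)_{\hat\beta}$ be the coefficient of degree $\hat\beta$ in the small quantum square of $D$. Its image under the transpose of $\Phi$ is $C(\beta)$ times the Gromov--Witten class
\[
 \epsilon_{0*}[\cmod_{g,n}(X,\beta)]^{\vir}\in H_*(\cmod_{g,n}\times X^n).
\]
\end{corollary}

\begin{proof}
By the divisor equation, $\ip{D,D,\Phi\alpha}^Y_{0,\hat\beta}=\ip{\Phi\alpha}^Y_{0,\hat\beta}$.
\end{proof}

\begin{corollary}\label{cor descendents}
Let $g\ge1$, and let $Y$ be the variety constructed for $(g,1)$. Every descendent invariant of $X$ in genus $g$, in any degree and with any number of marked points, is a polynomial in the primary genus $0$ invariants of $Y\times X$. The polynomial depends only on the insertions, the degree, and the linear and cohomological data in Theorem \ref{main}.
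\end{corollary}

\begin{proof}
The genus $0$ invariants of either factor are invariants of $Y\times X$, obtained by multiplying one insertion by the point class of the other factor. The genus $0$ descendents of $X$ are then given by the topological recursion relations and the divisor equation. By the dilaton and divisor equations, we may assume that our genus $g$ invariant has a marked point.

Let $\omega_j$ be the pull-back of $\psi\in H^2(\cmod_{g,1})$ under the map which keeps only the $j$th point. Theorem \ref{main} computes every integral of the form $\prod_j\omega_j^{a_j}ev_j^*\gamma_j$. On the stack of stable maps, $\psi_j-\omega_j$ is the sum of the virtual boundary divisors on which the $j$th point lies on a genus $0$ tail (compare \cite{km}). On such a divisor, the $\omega$ classes of all points on the tail restrict to the $\omega$ class of the node.

Given a monomial in the $\psi$, $\omega$ and evaluation classes, replace one factor $\psi_j$ by $\omega_j$ plus these divisors, and apply the splitting axiom. The resulting genus $g$ integrals have smaller degree in the $\psi$ classes, and their coefficients are constants or genus $0$ descendent invariants of $X$. The claim follows by induction.
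\end{proof}

\section{Examples}\label{sec examples}

\subsection{Calabi--Yau threefolds}
Let $X$ be a Calabi--Yau threefold and let $g\ge2$. Write $N_{g,\beta}$ for the invariant without marked points. Taking $n=k=0$ and $\alpha=1$, and using the divisor equation, we obtain
\[
 N_{0,\hat\beta}(Y)=C(\beta)\,N_{g,\beta}(X).
\]
For the quintic threefold, $\hat\beta$ runs through an arithmetic progression $u+av$ as the degree $a$ varies. So there are positive constants $C_1,C_2$ with
\[
 \sum_{a\ge0}N_{0,u+av}(Y)\,q^a=C_1\sum_{a\ge0}N_{g,a}(X)\,(C_2q)^a .
\]
Up to rescaling, the genus $g$ potential of the quintic is thus a subseries of the genus $0$ potential of a smooth projective variety.

\subsection{Genus zero}
The theorem also has content when $g=0$. For each $n\ge3$, take $\alpha=1\otimes\gamma_1\otimes\dots\otimes\gamma_n$. Then the $n$-point genus $0$ invariants of $X$, in all degrees at once, are one-point invariants of $Y$, up to the factor $C(\beta)$. So the terms of any fixed order in the large quantum product of $X$ are contained in the small quantum product of another smooth projective variety.

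\end{document}
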